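\documentclass[12pt]{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RP}{{\mathbb R}P}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\HP}{{\mathbb H}P}
\newcommand{\OP}{{\mathbb O}P}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\hp}{\tfrac{\pi}{2}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Cross blocking and Blaschke manifolds]
{Blocking geodesics by two points and rigidity for Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


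\begin{abstract}
A closed Riemannian manifold has cross blocking if two point obstacles suffice
to block the geodesics connecting any two distinct points whose distance is
less than the diameter. Lafont and Schmidt conjectured that this property
characterizes the compact rank one symmetric spaces. We prove that it is
equivalent to the equality of the diameter and the injectivity radius. We also
prove that a manifold satisfying this equality has at least the volume of its
symmetric model, and has the same volume only if it is isometric to the model.
With known results on the volume, this proves the conjecture in every
dimension not divisible by four, and for all manifolds except those with the
cohomology of a quaternionic projective space or of the Cayley plane. For these
it reduces the conjecture to the value of the volume.
\end{abstract}

\maketitle

\section{Introduction} \label{intro}

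This paper concerns the manifolds in which geodesics are easiest to block. In
a compact rank one symmetric space, two distinct points at distance less than
the diameter lie on a unique closed geodesic, and one obstacle on each of its
two arcs separates them. Lafont and Schmidt \cite{LS} called this property
cross blocking, and conjectured that no other closed manifold has it.

Our first lemma shares a step with an argument of Burns and Gutkin \cite{BG}, found
independently in \cite{LS}: cut a connecting geodesic at an obstacle, note that
either piece determines the whole, and compare the pieces with the injectivity
radius $\de$. They repeat the cut to bound the number of geodesics in terms of
the number of obstacles. We cut two geodesics stopped by the same
obstacle, and find that their total length is at least $4\de$. Short geodesics
therefore need separate obstacles. Our main technical result pushes this
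slightly past the length $4\de$. It shows that every closed manifold of
dimension at least two, except the round projective space $\RP^n$, has two
points at distance less than $\de+\ep$ that are connected by three disjoint
geodesics. See Proposition~\ref{main_prop} and Theorem~\ref{theta_thm}. It
follows that cross blocking is equivalent to the Blaschke condition,
$\de=\text{diameter}$. See Theorem~\ref{equiv_thm}.

We then extend the volume inequality of Berger and Kazdan to Blaschke manifolds
of every type. See Theorem~\ref{vol_thm}. By a theorem of Yang, this proves the
Blaschke conjecture, and with it the conjecture of Lafont and Schmidt, for
cohomology complex projective spaces. We do not obtain the full conjecture: in
the quaternionic and Cayley cases we need to know the volume. See
Theorem~\ref{rigid_thm}.

\medskip

The use of chords of a closed geodesic in this problem is due to Schmidt and
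Souto \cite{SS}. The splitting of the Jacobi fields in Lemma~\ref{jacobi_lem}
is related to Wilking's transversal Jacobi equation \cite{Wi}. The Blaschke
conjecture is an active subject, and we make no claim of priority for
Theorem~\ref{vol_thm}. Theorems~\ref{theta_thm} and~\ref{equiv_thm} do not
depend on it.

\section{Background and Previous Results} \label{back}

Unless we say otherwise, $M$ is a closed, connected, smooth Riemannian manifold
of dimension $n\ge2$, with injectivity radius $\de$ and diameter $D$. We set
$m=n-1$. Geodesics have unit speed, $|\al|$ is the length of a segment $\al$,
and $\ga_v$ is the geodesic with initial vector $v$. The {\em interior} of a
segment is the image of its open parameter interval.

\subsection{Cross blocking}
As in \cite{BG}, a geodesic from $p$ to $q$ {\em connects} these points if its
interior contains neither of them. Let $b(p,q)\le\infty$ be the least size of a
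subset of $M\setminus\{p,q\}$ that meets every geodesic connecting $p$ and $q$.

\begin{defin} \label{cross_def}
{\rm The manifold $M$ has {\em cross blocking} if $b(p,q)\le2$ whenever
$0<d(p,q)<D$.}
\end{defin}

\begin{conj}[Lafont and Schmidt \cite{LS}] \label{ls_conj}
A closed manifold with cross blocking is a compact rank one symmetric space.
\end{conj}

Lafont and Schmidt showed that manifolds with $\de=D$ have cross blocking, and
proved the converse under an additional regularity hypothesis. Schmidt and
Souto \cite{SS} proved that a manifold with cross blocking is a round sphere if
it also satisfies $b(p,p)=1$ for all $p$.

\begin{defin} \label{theta_def}
{\rm A {\em theta} on a pair of points $p\ne q$ consists of three geodesics
that connect $p$ and $q$ and have pairwise disjoint interiors. The manifold $M$
is {\em theta-free} if, for some $\ep>0$, there is no theta on any pair with
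$0<d(p,q)<\de+\ep$.}
\end{defin}

A theta forces $b(p,q)\ge3$. Thus a manifold with cross blocking and $\de<D$ is
theta-free.

\subsection{Blaschke manifolds}
We call $M$ a {\em Blaschke manifold} if $\de=D$. The Blaschke conjecture says
that these are the compact rank one symmetric spaces; see the survey \cite{Mc}.
The next proposition collects the facts that we need. Parts a) and b) are in
Chapters 5 and 7 of \cite{Be}. Part c) is due to Green \cite{Gr}, Berger and
Kazdan \cite[Appendices D, E]{Be}, Weinstein \cite{We} and Yang \cite{Ya1}.
Part d) is due to Yang \cite{Ya2}.

\begin{prop} \label{known_prop}
Let $M$ be a Blaschke manifold, scaled so that $\de=\pi/2$.

\noindent a) Every geodesic is a simple closed geodesic of length $\pi$.

\noindent b) There is $k\in\{0,1,3,7,m\}$ such that $\ga(\pi/2)$ is conjugate
to $\ga(0)$ with multiplicity $k$ along every geodesic $\ga$. There is a compact
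rank one symmetric space $M_0$ of diameter $\pi/2$ with the same $n$ and $k$,
the {\em model} of $M$. It is $\RP^n$, $\CP^{n/2}$, $\HP^{n/4}$, $\OP^2$ or
$S^n$ respectively, and it has the same integral cohomology ring as $M$. If
$k>0$, then $M$ is simply connected.

\noindent c) If $M_0$ is $S^n$ or $\RP^n$, then $M$ is isometric to $M_0$.

\noindent d) If $M_0$ is $\CP^{n/2}$, then $\Vol M=\Vol M_0$.
\end{prop}

Yang states d) for Blaschke manifolds homotopy equivalent to $\CP^{n/2}$. By b)
this hypothesis is automatic.

\subsection{Broken geodesics} \label{broken}
Fix a large $N$. For $p,q\in M$ consider
$$
E_{p,q}(x_1,\dots,x_{N-1})=N\sum_{i=1}^N d(x_{i-1},x_i)^2,\qquad x_0=p,\ x_N=q,
$$
on the set where consecutive distances are less than $\de$. Its critical points
are the equal subdivisions of geodesics from $p$ to $q$. The critical value is
the square of the length, and the index and nullity are those of the geodesic
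\cite[\S\S15, 16]{Mi}.

We use two further standard facts. First, an isolated critical point of a
smooth function which is a local minimum is a zero of degree $1$ of the
gradient \cite{Am}. Second, by Klingenberg's lemma \cite[Chapter 5]{CE}, either
some geodesic of length $\de$ has conjugate endpoints, or there is a closed
geodesic of length $2\de$. We call a closed geodesic of length $2\de$ a
{\em systole}.

\section{Key Lemmas} \label{keysect}

\subsection{Cutting geodesics}
Part a) of the first lemma is classical. Part b) uses a cut like the one in \cite{BG}.

\begin{lem} \label{cut_lem}
a) Two distinct geodesics from $p$ to $q$ have total length at least $2\de$. A
geodesic loop has length at least $2\de$, and if equality holds it is a simple
closed geodesic.

\noindent b) Let $\al\ne\be$ connect $p$ and $q$, and suppose that
$\al(s)=\be(t)$ with $0<s<|\al|$ and $0<t<|\be|$. Then
$$
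s+t\ge2\de\qquad\text{and}\qquad(|\al|-s)+(|\be|-t)\ge2\de.
$$
In particular, $\al$ and $\be$ have disjoint interiors if $|\al|+|\be|<4\de$.

\noindent c) Three distinct geodesics from $p$ to $q$, each shorter than
$2\de$, form a theta.
\end{lem}

\begin{proof}
a) Let $\al\ne\be$ go from $p$ to $q$, with $|\al|\le|\be|$. We allow $\al$ to
be constant, which covers the case of a loop. We may assume that $|\al|<\de$.
Then $|\be|>\de$ and $d(p,\be(\de))=\de$. Hence
$|\be|-\de\ge d(\be(\de),q)\ge\de-|\al|$.

Let $\si$ be a loop of length $2\de$. If it had a corner, then
$d(\si(t),\si(2\de-t))<2t$ for small $t>0$. The minimal geodesic between these
two points and $\si|_{[t,2\de-t]}$ would have total length less than $2\de$.
Thus $\si$ is closed. It is simple because it contains no shorter loop.

b) A geodesic connecting $p$ and $q$ is determined by any initial piece, since
it must stop on first reaching $q$. Hence $\al|_{[0,s]}$ and $\be|_{[0,t]}$ are
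distinct, and a) applies to them. The terminal pieces are treated in the same
way.

c) By a) these geodesics are injective, so $p\neq q$ and they connect $p$ and
$q$. Now use b).
\end{proof}

\begin{lem} \label{conj_lem}
If $M$ is theta-free, then no geodesic of length $\de$ has conjugate endpoints.
In particular $M$ has a systole.
\end{lem}

\begin{proof}
Suppose that $\ga(\de)$ is conjugate to $p=\ga(0)$. Write $E_t=E_{p,\ga(t)}$,
and let $x_t$ be the critical point given by $\ga|_{[0,t]}$. By
Lemma~\ref{cut_lem}c), for $t$ near $\de$ the function $E_t$ has at most two
critical points with value below $4\de^2$.

Thus $x_\de$ is a global minimum of $E_\de$ and an isolated critical point.
Choose a closed coordinate ball $B$ around it that contains no other critical
point and on which $E_\de<4\de^2$. Then $E_\de>\de^2$ on $\partial B$, and
$\nabla E_\de$ has degree $1$ on $B$.

For $t$ slightly greater than $\de$, the degree of $\nabla E_t$ on $B$ is still
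$1$, and $E_t|_B$ has a minimum at an interior point $y_t$. The critical point
$x_t$ is nondegenerate of positive index, so $x_t\ne y_t$. These are the only
critical points in $B$. Their local degrees are $\pm1$ and $1$, and cannot add
up to $1$.
\end{proof}

The next lemma is a known bifurcation result; see \cite{PPT}. We include a
short proof.

\begin{lem} \label{bif_lem}
Let $\ga(t_0)$ be the first point conjugate to $p=\ga(0)$ along $\ga$. Then
there are $t_j\to t_0$ and geodesics $\be_j\ne\ga|_{[0,t_j]}$ from $p$ to
$\ga(t_j)$ that converge to $\ga|_{[0,t_0]}$.
\end{lem}

\begin{proof}
Let $f_t=E_{p,\ga(t)}-t^2$, in coordinates centered at the critical point given
by $\ga|_{[0,t]}$. If the claim fails, then $0$ is the only critical point of
$f_t$ in a fixed closed ball $B_r$, for all $t$ in a closed interval around
$t_0$. Choose $c>0$ and $\rho<r/2$ such that, for these $t$, we have
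$|\nabla f_t|\ge c$ on $B_r\setminus B_{r/2}$ and $f_t<cr/2$ on $B_\rho$.

Let $t<t_0$, so that $0$ is a nondegenerate local minimum. A downward gradient
trajectory from $B_\rho$ either enters $\{f_t<0\}$ before it reaches
$\partial B_r$, or stays in $B_r$ and converges to $0$. These alternatives are
exclusive and open. By connectedness the second always holds, and so $f_t\ge0$
on $B_\rho$.

Letting $t\to t_0$, we get $f_{t_0}\ge0$ on $B_\rho$. The inequality is strict
on $\partial B_{\rho/2}$, since a zero would be a critical point. Hence, for $t$
slightly greater than $t_0$, the function $f_t$ has a local minimum inside
$B_{\rho/2}$. This must be $0$, which has positive index, a contradiction.
\end{proof}

\begin{lem} \label{chord_lem}
Let $M$ be theta-free and let $\ga$ be a systole. A geodesic $\si$ that starts
at $p\in\ga$ and is not tangent to $\ga$ can meet $\ga$ only at $p$.
\end{lem}

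\begin{proof}
The geodesic $\si$ is nowhere tangent to $\ga$, so it meets $\ga$ at a discrete
set of times. Suppose that it meets $\ga\setminus\{p\}$. Cut it at the first
such point $q$, and at the last preceding visit to $p$. The resulting piece and
the two arcs of $\ga$ form a theta on $(p,q)$, and $0<d(p,q)\le\de$.
\end{proof}

\subsection{Geodesics close to systoles} \label{near}
In this subsection $M$ is theta-free and $p$ lies on a systole. Let $S$ be the
unit sphere of $T_pM$, and let $\La\subset S$ consist of the initial vectors of
systoles. This set is compact, and $\La=-\La$. We identify $T_xM$ with $T_pM$
for $x$ near $p$ by a smooth orthonormal frame.

Consider geodesics whose endpoints tend to $p$ and whose lengths tend to
$2\de$. By Lemma~\ref{cut_lem}a), they can accumulate only on systoles through
$p$.

\begin{lem} \label{disj_lem}
Let $x_j\ne y_j$ tend to $p$, and suppose that the initial vectors of the
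minimal geodesics $\si_j$ from $x_j$ to $y_j$ tend to $u$. Let $\tau_j$ be
geodesics from $x_j$ to $y_j$ with $|\tau_j|\to2\de$ and
$\dot\tau_j(0)\to v\in\La$.

\noindent a) If $u\ne v$, then for large $j$ the geodesic $\tau_j$ connects
$x_j$ and $y_j$, and its interior is disjoint from that of $\si_j$.

\noindent b) Let $\tilde\tau_j\ne\tau_j$ be a second such sequence, with limit
vector $\tilde v\ne-v$. If $u$ is not in the span of $v$ and $\tilde v$, then
$\tau_j$ and $\tilde\tau_j$ have disjoint interiors for large $j$.
\end{lem}

\begin{proof}
a) If $\tau_j$ returns to $x_j$, it does so after time at least $2\de$. The
rest of $\tau_j$ then has length $o(1)$, so it is $\si_j$. If this happens for
infinitely many $j$, then $u=v$. The same holds if $\tau_j$ passes through
$y_j$. Disjointness follows from Lemma~\ref{cut_lem}b).

b) Suppose that $z_j=\tau_j(s_j)=\tilde\tau_j(t_j)$ is a common interior point,
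along a subsequence with $s_j\to s$ and $t_j\to t$. Both geodesics are
connecting by a), so Lemma~\ref{cut_lem}b) gives $s+t=2\de$.

Assume first that $0<s<2\de$. Then $\ga_v$ and $\ga_{\tilde v}$ meet at a point
other than $p$. Lemma~\ref{chord_lem} gives $\tilde v=\pm v$, so $\tilde v=v$.
As $\ga_v$ is simple, $s=t=\de$. Thus $\exp_{x_j}$ maps two distinct vectors,
both tending to $\de v$, to $z_j$. This contradicts Lemma~\ref{conj_lem}.

In the remaining case we may assume that $s=0$. Put $r_j=|\tilde\tau_j|-t_j$,
so that $r_j\to0$. In normal coordinates at $p$,
$$
y_j-x_j=s_jv+r_j\tilde v+o(s_j+r_j).
$$
Since $\tilde v\ne-v$, the norm of $s_jv+r_j\tilde v$ is at least a fixed
multiple of $s_j+r_j$. Hence $u$ lies in the span of $v$ and $\tilde v$, a
contradiction.
\end{proof}

We will find such geodesics as critical points of a function on $S$. Let
$U=\{\xi\in S:\dist(\xi,\La)\le\rho\}$, where $\rho>0$ is small. For $v\in\La$
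we have $\exp_p(-\de v)=\exp_p(\de v)$, and $\exp_p$ is a local diffeomorphism
at $-\de v$ by Lemma~\ref{conj_lem}. Hence, for $x,y$ near $p$ and $\xi$ in a
neighborhood of $U$, there is a unique $w$ near $-\de\xi$ with
$\exp_yw=\exp_x(\de\xi)$. It depends smoothly on $(x,y,\xi)$. Set
$$
F_{x,y}(\xi)=\de+|w|.
$$
For $u\in S$ and small $\ep>0$, let $F^\ep_u$ denote $F_{x,y}$ with
$x=\exp_p(-\ep u)$ and $y=\exp_p(\ep u)$.

\begin{lem} \label{F_lem}
a) If $\xi$ is a critical point of $F_{x,y}$, then the geodesic from $x$ with
initial vector $\xi$ and length $F_{x,y}(\xi)$ ends at $y$. If $x,y$ are close
enough to $p$, every geodesic from $x$ to $y$ of length close enough to $2\de$
arises in this way.

\noindent b) We have $F_{p,p}\ge2\de$, with equality exactly on $\La$.

\noindent c) Uniformly in $u\in S$ and $\xi\in U$,
$$
F^\ep_u(\xi)=F_{p,p}(\xi)+2\ep\langle u,\xi\rangle
+O\big(\ep^2+\ep\dist(\xi,\La)\big).
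$$
\end{lem}

\begin{proof}
a) The number $F_{x,y}(\xi)$ is the length of a curve from $x$ to $y$ made of
two geodesics that meet at $\exp_x(\de\xi)$. By the Gauss lemma and
Lemma~\ref{conj_lem}, as $\xi$ varies the break point moves in a hypersurface
orthogonal to the first geodesic. So $\xi$ is critical exactly when the second
geodesic is also orthogonal to it. Since the curve is close to a systole, this
means that it is unbroken. Conversely, a geodesic $\tau$ as in the statement is
close to a systole, so $\xi=\dot\tau(0)$ is interior to $U$ and
$w=-(|\tau|-\de)\dot\tau(|\tau|)$.

b) For $x=y=p$ we have $|w|\ge d(p,\exp_p\de\xi)=\de$. If equality holds, then
$\xi$ is a minimum, hence critical, and it gives a loop of length $2\de$.

c) The derivative in $\ep$ at $\ep=0$ is smooth in $(u,\xi)$. By the first
variation formula it equals $2\langle u,\xi\rangle$ when $\xi\in\La$.
\end{proof}

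By b), the minimum points of $F_{x,y}$ on $U$ approach $\La$ as $x,y\to p$. In
particular they are critical points, with values tending to $2\de$.

\subsection{Determinants of Jacobi fields}
Let $X$ be a continuous function on an interval $(0,\ell)$ with values in the
positive definite $d\times d$ matrices. For $a<b$ set
$$
[X](a,b)=[X](b,a)=\frac{\det\int_a^bX}{\sqrt{\det X(a)\det X(b)}}.
$$
The following lemma is a logarithmic form of the inequality of Berger and
Kazdan \cite[Appendices D, E]{Be}, and the proof follows Kazdan's.

\begin{lem} \label{kazdan_lem}
Let $Y(t)=\sin^2(\pi t/\ell)X(t)$, and suppose that $\log\det Y$ is bounded.
Then for $0<r<\ell$,
$$
\frac1\ell\int_0^\ell\log[X](s,\,s+r\bmod\ell)\,ds\ \ge\
d\log\Big(\frac\ell\pi\sin\frac{\pi r}\ell\Big).
$$
The integrand is bounded below, and equality holds only if $Y$ is constant.
\end{lem}

\begin{proof}
By scaling we may take $\ell=\pi$. Let $f=\log\det Y$. Let $(a,b)$ be the
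interval with endpoints $s$ and $s+r\bmod\pi$, and let $\mu_s$ be the
probability measure on it proportional to $dt/\sin^2t$. Since $b-a$ is $r$ or
$\pi-r$, we have $\int_a^bdt/\sin^2t=\sin r/(\sin a\sin b)$. The concavity of
$\log\det$ gives
$$
\log[X](a,b)\ge d\log\sin r+\int f\,d\mu_s-\tfrac12\big(f(a)+f(b)\big).
$$
The last term integrates over $s$ to $\int_0^\pi f$. It therefore suffices to
show that $\int_0^\pi\mu_s\,ds$ is Lebesgue measure.

The density of this measure at $t$ is $g(t)/(\sin r\sin^2t)$, where $g(t)$ is
the integral of $\sin a\sin b$ over those $s$ for which $a<t<b$. Two intervals
have $t$ as an endpoint; their other endpoints are $t\pm r\bmod\pi$. Reduction
modulo $\pi$ changes both the sign of the sine and the side on which the
interval lies. So in all cases
$$
g'(t)=\sin t\,\big(\sin(t+r)-\sin(t-r)\big)=2\sin r\sin t\cos t.
$$
As $g(0)=0$, we get $g(t)=\sin r\sin^2t$, as required.

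In the case of equality, strict concavity shows that $Y$ is constant on
$(a,b)$ for almost every $s$. These intervals cover $(0,\pi)$.
\end{proof}

Now let $M$ be a Blaschke manifold with $\de=\pi/2$, and let $\ga$ be a
geodesic. In a parallel orthonormal frame, the normal Jacobi equation along
$\ga$ is $J''+R(t)J=0$. Let $A(s,t)$ be the matrix solution in $t$ with
$A(s,s)=0$ and $\partial_tA(s,s)=I$, and set
$$
j(s,t)=|\det A(s,t)|.
$$
This function is symmetric. It has period $\pi$ in each variable, because the
geodesic flow has period $\pi$. Hence, for $0<t-s<\pi$, the matrix $A(s,t)$ is
invertible unless $t-s=\pi/2$, when its kernel has dimension $k$.

\begin{lem} \label{jacobi_lem}
Suppose that $0<k<m$. For $0<r<\pi/2$ we have
$$
\frac1\pi\int_0^\pi\log j(s,s+r)\,ds\ \ge\ \log\big(\sin^mr\,\cos^kr\big).
$$
If equality holds for some $r$, then $R(t)$ is constant on $(0,\pi/2)$, with
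eigenvalues $4$ and $1$ of multiplicities $k$ and $m-k$.
\end{lem}

\begin{proof}
Let $B(t)=A(0,t)$, and let $C$ be the matrix solution with $C(0)=I$ and
$C'(0)=0$. For $t\in(0,\pi)$, $t\ne\pi/2$, set
$$
P=-B^{-1}C,\qquad H=(B^TB)^{-1}.
$$
The Wronskian identities show that $P$ is symmetric, that $P'=H$, and that
\begin{equation} \label{A_eq}
A(s,t)=B(t)\big(P(t)-P(s)\big)B(s)^T.
\end{equation}

Choose the frame so that $\ker B(\pi/2)=\R^k\times\{0\}$, and write matrices in
blocks of sizes $k$ and $m-k$. In particular $B=(B_1,B_2)$. We have
$B_1=(t-\hp)\tilde B_1$ with $\tilde B_1$ smooth. The matrix
$\tilde B=(\tilde B_1,B_2)$ is invertible at $\pi/2$, because $B_1'(\pi/2)$ and
$B_2(\pi/2)$ are injective and the symmetry of $B^TB'$ makes their images
orthogonal. The last $m-k$ rows of $B^{-1}$ are those of $\tilde B^{-1}$.
Therefore $P_{22}$ and $H_{22}$ extend smoothly to all of $(0,\pi)$, with
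$P_{22}'=H_{22}>0$.

For a symmetric matrix $Z$ with $Z_{22}>0$, let
$Z^\flat=Z_{11}-Z_{12}Z_{22}^{-1}Z_{21}$. Then $\det Z=\det Z^\flat\det Z_{22}$
and
\begin{equation} \label{schur_eq}
\langle Z^\flat x,x\rangle=\min_y\,\langle Z(x,y),(x,y)\rangle.
\end{equation}
In particular $(Z+W)^\flat\ge Z^\flat+W^\flat$. Note that
$H^\flat=(B_1^TB_1)^{-1}$.

For $0<s<t<\pi$ with $s,t\ne\pi/2$, put
$\Sigma(s,t)=\big(P(t)-P(s)\big)^\flat$. Then
\begin{equation} \label{super_eq}
\Sigma(s,u)\ge\Sigma(s,t)+\Sigma(t,u)\quad(s<t<u),\qquad\Sigma(s,s+\hp)=0.
\end{equation}
The equality holds because, by \eqref{A_eq}, the matrix $P(s+\hp)-P(s)$ has
rank $m-k$, which is already the rank of its lower right block. Equation
\eqref{A_eq} also gives $j=j_1j_2$, where
$$
j_1(s,t)=j_1(t,s)=
\frac{|\det\Sigma(s,t)|}{\sqrt{\det H^\flat(s)\det H^\flat(t)}},
\qquad j_2=[H_{22}].
$$

Define $X_0(t)=H^\flat(t)$ and $X_1(t)=H^\flat(t+\hp)$ on $(0,\pi/2)$. The
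matrix $B$ vanishes to first order at $0$ and $\pi$, and $B_1$ does so at
$\pi/2$ as well. Hence Lemma~\ref{kazdan_lem} applies to $X_0$ and $X_1$ with
$\ell=\pi/2$, and to $H_{22}$ with $\ell=\pi$. Reading arguments modulo $\pi$,
we obtain first
\begin{equation} \label{j2_eq}
\frac1\pi\int_0^\pi\log j_2(s,s+r)\,ds\ge(m-k)\log\sin r.
\end{equation}

To estimate $j_1$, take $0<a<b<\pi/2$. By \eqref{schur_eq},
\begin{equation} \label{inside_eq}
\Sigma(a,b)\ge\int_a^bX_0,\qquad\Sigma(a+\hp,b+\hp)\ge\int_a^bX_1.
\end{equation}
Now apply \eqref{super_eq} to the triples $a<b<a+\hp$ and $a<a+\hp<b+\hp$. This
gives
$$
-\Sigma(b,a+\hp)\ge\int_a^bX_0,\qquad\Sigma(a,b+\hp)\ge\int_a^bX_1.
$$
It follows that each of the products
$$
j_1(a,b)\,j_1(a+\hp,b+\hp)\qquad\text{and}\qquad j_1(b,a+\hp)\,j_1(a,b+\hp)
$$
is at least $[X_0](a,b)\,[X_1](a,b)$.

Let $0<s<\pi/2$, and let $a<b$ be the points $s$ and $s+r\bmod\pi/2$. Then
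$j_1(s,s+r)\,j_1(s+\hp,s+r+\hp)$ is the first of these products if $s+r<\pi/2$,
and the second if $s+r>\pi/2$. Integrating over $s$ and using
Lemma~\ref{kazdan_lem} twice, we get
\begin{equation} \label{j1_eq}
\frac1\pi\int_0^\pi\log j_1(s,s+r)\,ds\ge k\log(\sin r\cos r).
\end{equation}
The sum of \eqref{j2_eq} and \eqref{j1_eq} is the required inequality.

Suppose that it is an equality. Then $\sin^2t\,H_{22}(t)$ and
$\sin^2(2t)\,H^\flat(t)$ are constant on $(0,\pi/2)$. Moreover the first
inequality in \eqref{inside_eq} is an equality whenever $b=a+r$, since its two
sides have the same determinant. For each $x$, a single vector $y$ then attains
the minimum in \eqref{schur_eq} for all $H(t)$ with $a\le t\le a+r$. Thus
$H_{22}^{-1}H_{21}$ is constant on $(0,\pi/2)$.

Since $t^2H(t)\to I$ as $t\to0$, we conclude that $H_{21}=0$ and that
$B^TB=L^2$, where
$$
L(t)=\diag\big(\tfrac12\sin2t\cdot I_k,\ \sin t\cdot I_{m-k}\big).
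$$
Write $B=OL$ with $O$ orthogonal. The matrix $B^TB'-LL'=L\,O^TO'\,L$ is both
symmetric and skew, so $O$ is constant. Hence $B=L$ and
$R=-B''B^{-1}=\diag(4I_k,I_{m-k})$.
\end{proof}

\section{Main Results} \label{mainsect}

We begin with the main technical result.

\begin{prop} \label{main_prop}
Let $M$ be theta-free. If $p$ lies on a systole, then every geodesic through
$p$ is a systole.
\end{prop}

\begin{proof}
We use the notation of Section~\ref{near}. Let $V$ be the span of $\La$, and
let $\Pi$ be the orthogonal projection onto $V$. We must show that $\La=S$.

\medskip
\noindent{\em Step 1: $\La=S\cap V$.}
There is $c>0$ such that for each $u\in S\cap V$ some $v\in\La$ satisfies
$\langle u,v\rangle\le-c$. For such $u$ and small $\ep$, Lemma~\ref{F_lem}
gives
$$
\min F^\ep_u\le2\de-2c\ep+O(\ep^2)<2\de.
$$
Two distinct minimum points would give two geodesics shorter than $2\de$, which
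would form a theta with the minimal geodesic by Lemma~\ref{cut_lem}c). So the
minimum point $\xi_\ep(u)$ is unique, and hence continuous in $u$.

Parts b) and c) of Lemma~\ref{F_lem} now show that
$\langle u,\xi_\ep(u)\rangle<0$ for small $\ep$. Thus the map
$u\mapsto-\Pi\xi_\ep(u)/|\Pi\xi_\ep(u)|$ of $S\cap V$ to itself is homotopic to
the identity, and so it is onto. As $\ep\to0$, the points $\xi_\ep(u)$ approach
the closed symmetric set $\La$ uniformly. The claim follows.

\medskip
\noindent{\em Step 2: $\dim V\ge2$.}
Suppose that $\La=\{\pm v\}$, and let $\ga=\ga_v$. We claim that a geodesic
$\si$ from $p$ that is not tangent to $\ga$ never returns to $\ga$.

Otherwise let $\ell$ be the first return time. By Lemma~\ref{chord_lem},
$\si(\ell)=p$. Put $a=\dot\si(0)$ and $u=-\dot\si(\ell)$. Neither vector is
$\pm v$, and $a\ne u$ because a geodesic cannot retrace itself. Near $p$, the
loop $\si|_{[0,\ell]}$ consists of two radial segments with directions $a$ and
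$u$. Take $\ep_j\to0$ and $y_j=\si(\ell-\ep_j)=\exp_p(\ep_ju)$. Then
$\al_j=\si|_{[0,\ell-\ep_j]}$ and the minimal geodesic $\si_j$ connect $p$ and
$y_j$, and have disjoint interiors.

Minimizing $F_{p,y_j}$ on each of the two components of $U$, we obtain
geodesics $\tau_j^\pm$ from $p$ to $y_j$ that converge to $\ga_{\pm v}$. By
Lemma~\ref{disj_lem}a), they are connecting and miss the interior of $\si_j$.
As $M$ is theta-free, for large $j$ each of them has a common interior point
$z_j^\pm$ with $\al_j$. These points tend to $p$, the only point of $\ga$ on
the loop.

Near its start, $\tau_j^\pm$ is a radial segment with direction close to
$\pm v$, and does not meet $\al_j$ away from $p$. So $z_j^\pm$ is near the end
of $\tau^\pm_j$. In normal coordinates at $p$ we get
$$
\ep_ju=z_j^\pm+r_j^\pm\big(\pm v+o(1)\big),\qquad r_j^\pm>0.
$$
Since $u\ne\pm v$, the point $z_j^\pm$ is not a multiple of $u$, so it is a
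positive multiple of $a$. The vectors $a$ and $v$ are independent. Dividing by
$\ep_j$ and passing to the limit, we find
$$
u=s^+a+r^+v=s^-a-r^-v,\qquad s^\pm,r^\pm\ge0.
$$
Hence $r^\pm=0$ and $u=a$. This contradiction proves the claim.

Thus every geodesic from $p$ to a point of $\ga$ runs along $\ga$. By
Lemma~\ref{bif_lem}, no point is conjugate to $p$ along $\ga_{\pm v}$. So all
geodesics from $p$ to $q=\ga(\de)$ are nondegenerate of index $0$. By
\cite[Theorem 17.3]{Mi}, the space of paths from $p$ to $q$ has contractible
components, each containing exactly one geodesic. Therefore $M$ is aspherical
and $\pi_1(M)\cong\Z$ is generated by $\ga$. Then $M$ is homotopy equivalent to
a circle, which is impossible since $H_n(M;\Z/2)\ne0$ and $n\ge2$.

\medskip
From now on assume that $V\ne T_pM$.

\medskip
\noindent{\em Step 3: for small $\ep$ and every $u\in S$, the function
$F^\ep_u$ has a unique minimum point $\xi_\ep(u)$ in $U$.}
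Otherwise there are $\ep_j\to0$ and $u_j\to u$ such that
$F_j=F^{\ep_j}_{u_j}$ has two minimum points. As in Step 1, this forces
$\min F_j\ge2\de$. By Lemma~\ref{F_lem}c), we get $\langle u,v\rangle\ge0$ for
all $v\in\La$. Hence $u$ is orthogonal to $V$.

By Steps 1 and 2, the set $\La$ is a connected great sphere. The two minimum
points are at distance $o(1)$ from it. So there are numbers $c_j>\min F_j$,
with $c_j\to2\de$, such that both points lie in one component of
$\{F_j\le c_j\}$. For large $j$ this component is a compact subset of the
interior of $U$. It contains a third critical point, since otherwise the
downward gradient flow would split it into two open basins.

We obtain three distinct geodesics with the same endpoints and with lengths
tending to $2\de$. Along a subsequence their initial vectors converge in $\La$.
Three unit vectors cannot be pairwise opposite, so Lemma~\ref{disj_lem}b)
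applies to two of the geodesics. By Lemma~\ref{disj_lem}a), these two form a
theta with the minimal geodesic, a contradiction.

\medskip
\noindent{\em Step 4.}
By uniqueness, $\xi_\ep$ is continuous on $S$. Replacing $u$ by $-u$
interchanges the two endpoints. By Lemma~\ref{F_lem}a), the reverse of the
geodesic given by $\xi_\ep(u)$ comes from a critical point of $F^\ep_{-u}$ with
the same value. By symmetry $\min F^\ep_u=\min F^\ep_{-u}$, and so this
critical point is $\xi_\ep(-u)$. The geodesic is close to a systole, and hence
$\xi_\ep(-u)=-\xi_\ep(u)+o(1)$ uniformly as $\ep\to0$. For small $\ep$ the map
$$
u\mapsto\Pi\big(\xi_\ep(u)-\xi_\ep(-u)\big)
$$
from $S$ to $V$ is therefore odd, continuous and nowhere zero. Since
$\dim V<n$, this contradicts the Borsuk--Ulam theorem. Thus $V=T_pM$, and
$\La=S$ by Step 1.
\end{proof}

\begin{thm} \label{theta_thm}
Let $M$ be a closed Riemannian manifold of dimension $n\ge2$ that is not
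homothetic to the round $\RP^n$. Then for every $\ep>0$ there is a theta on a
pair of points with $0<d(p,q)<\de+\ep$.
\end{thm}

\begin{proof}
Suppose that $M$ is theta-free. By Lemma~\ref{conj_lem}, some point $p$ lies on
a systole. By Proposition~\ref{main_prop}, all geodesics through $p$ are
systoles, so every point of $M$ lies on a systole. A second application of the
proposition shows that all geodesics are systoles. Hence $D\le\de$, and $M$ is
a Blaschke manifold. Lemma~\ref{conj_lem} gives $k=0$, so $M$ is a round
$\RP^n$ by Proposition~\ref{known_prop}c).
\end{proof}

\begin{thm} \label{equiv_thm}
A closed Riemannian manifold has cross blocking if and only if it is a Blaschke
manifold.
\end{thm}

\begin{proof}
Suppose that $\de<D$. Then $M$ is not a round $\RP^n$, and
Theorem~\ref{theta_thm} with $\ep=D-\de$ gives a pair with $0<d(p,q)<D$ and
$b(p,q)\ge3$.

The converse is in \cite{LS}; we recall the argument. Let $\de=D$ and
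$0<d(p,q)<\de$. Any geodesic from $p$ to $q$ runs along a simple closed
geodesic of length $2\de$, whose shorter arc is the unique minimal geodesic
from $p$ to $q$. So only two geodesics connect $p$ and $q$.
\end{proof}

If we also block the pairs at distance $D$, we get a characterization of a
single space.

\begin{corol} \label{rp_cor}
A closed Riemannian manifold of dimension $n\ge2$ satisfies $b(p,q)\le2$ for
all $p\ne q$ if and only if it is homothetic to the round $\RP^n$.
\end{corol}

\begin{proof}
Two distinct points of $\RP^n$ are connected only by the two arcs of the
projective line through them. The converse is Theorem~\ref{theta_thm}.
\end{proof}

We turn to the rigidity of Blaschke manifolds.

\begin{thm} \label{vol_thm}
Let $M$ be a Blaschke manifold of diameter $\pi/2$ with model $M_0$. Then
$\Vol M\ge\Vol M_0$, with equality only if $M$ is isometric to $M_0$.
\end{thm}

\begin{proof}
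By Proposition~\ref{known_prop}c) we may assume that $0<k<m$. Let $j_v$ be the
function $j$ for the geodesic $\ga_v$. Polar coordinates at any point $p$ give
$$
\Vol M=\int_{S_pM}\int_0^{\pi/2}j_v(0,r)\,dr\,dv.
$$
We integrate over $p$ and use the invariance of the Liouville measure on the
unit tangent bundle $SM$. By Jensen's inequality and Lemma~\ref{jacobi_lem},
\begin{align*}
(\Vol M)^2&=\int_{SM}\int_0^{\pi/2}\frac1\pi\int_0^\pi j_v(s,s+r)\,ds\,dr\,dv\\
&\ge\Vol M\cdot\Vol S^m\int_0^{\pi/2}\sin^mr\,\cos^kr\,dr
=\Vol M\cdot\Vol M_0.
\end{align*}

Suppose that equality holds. Then equality holds in Lemma~\ref{jacobi_lem} for
almost every $(v,r)$. By continuity, for every unit vector $v$ the Jacobi
operator $R(\cdot,v)v$ has eigenvalues $4$ and $1$ on $v^\perp$, with
multiplicities $k$ and $m-k$, and $(\nabla_vR)(\cdot,v)v=0$. The last identity
implies that $M$ is locally symmetric \cite[Chapter 2]{Be}. Being simply
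connected and positively curved, $M$ is a compact rank one symmetric space. The
eigenvalues and their multiplicities identify it with $M_0$.
\end{proof}

\begin{thm} \label{rigid_thm}
Let $M$ be a closed Riemannian manifold with cross blocking, scaled to have
diameter $\pi/2$. Then one of the following holds.

\noindent i) $M$ is a compact rank one symmetric space.

\noindent ii) $M$ is a Blaschke manifold whose model is $\HP^a$, $a\ge2$, or
$\OP^2$, and its volume is strictly larger than that of the model.

In particular, Conjecture~\ref{ls_conj} and the Blaschke conjecture hold in
every dimension not divisible by four, and for cohomology complex projective
spaces of every dimension.
\end{thm}

\begin{proof}
By Theorem~\ref{equiv_thm}, $M$ is a Blaschke manifold. If its model is $S^n$
or $\RP^n$, use Proposition~\ref{known_prop}c). If it is $\CP^{n/2}$, combine
Proposition~\ref{known_prop}d) with Theorem~\ref{vol_thm}. For the other models
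use Theorem~\ref{vol_thm} alone. The statement about the Blaschke conjecture
follows because Blaschke manifolds have cross blocking.
\end{proof}

\section{Examples, conjectures and open problems} \label{examples}

Theorem~\ref{theta_thm} needs compactness. On the flat cylinder
$S^1\times\R$, the midpoints of all the geodesics from $p$ to $q$ form a set of
two points. Thus $b(p,q)\le2$ for all $p\ne q$, although the injectivity radius
is finite and the diameter is infinite. The homological argument in Step 2 is
what excludes this behavior for closed manifolds.

The bound on the distance in Theorem~\ref{theta_thm} cannot be lowered below
$\de$. In a Blaschke manifold with $k>0$, thetas occur only on pairs at
distance exactly $\de$.

\medskip

The theorem of Schmidt and Souto also assumes that $b(p,p)=1$. Unlike cross
blocking, this condition does not imply the Blaschke property. Let $M$ be the
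quotient of the unit sphere $S^3\subset{\mathbb C}^2$ by the scalar action of
the cube roots of unity, and let $p$ be the image of $x\in S^3$. A geodesic
connecting $p$ to itself lifts either to a full great circle through $x$, or to
an arc of the Hopf circle from $x$ to $e^{\pm2\pi i/3}x$. In both cases its
midpoint is the image of $-x$. Thus $b(p,p)=1$ for every $p$, while
$\de=\pi/3$ and $D=\pi/2$. It would be interesting to classify the manifolds
with this property.

\medskip

By Theorems~\ref{equiv_thm} and~\ref{vol_thm}, the remaining cases of
Conjecture~\ref{ls_conj} and of the Blaschke conjecture are equivalent to the
following case of the so-called weak Blaschke conjecture.

\begin{conj} \label{weak_conj}
A Blaschke manifold of diameter $\pi/2$ whose model is $\HP^a$ or $\OP^2$ has
the volume of its model.
\end{conj}

This volume problem has been studied by Reznikov \cite{Re1,Re2}; see also
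\cite{Mc}. Wherever his results give the standard volume, they exclude case ii)
of Theorem~\ref{rigid_thm}. We have not verified that they cover every Blaschke
manifold with these models, and so we have not used them.

Finally, we do not know whether the number three is optimal. Must a closed
manifold with $\de<D$ have a pair of points with $0<d(p,q)<D$ and
$b(p,q)\ge4$?

\end{document}
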